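\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dy}{\partial_y}
\newcommand{\ds}{\partial_s}
\newcommand{\db}{\partial^\beta}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\OK}{\Omega_{\rm kin}}
\newcommand{\OF}{\Omega_{\rm fl}}
\newcommand{\qed}{\hfill$\square$\vskip2mm}
\newcommand{\step}[1]{\vskip2mm\noindent{\it #1}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\title{Global derivation of the Boltzmann/Euler coupling\\ through nonlinear Milne layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} We consider the hard-sphere Boltzmann equation on a three-dimensional torus, with Knudsen number $1$ in a slab and $\eps$ outside it. The initial value is smooth, independent of $\eps$, at equilibrium near the two interfaces, and close to a Maxwellian which crosses them at a non-characteristic speed. We prove that the limit $\eps\to0$ couples the Boltzmann equation to the full compressible Euler system through the nonlinear Milne problem. After an initial layer, the convergence is uniform for all times, with the optimal rate $\sqrt\eps$. The coupled system has a unique small global solution: the kinetic slab, however thin, prevents the formation of shocks from small data.
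\vskip0.3cm
\noindent{\bf MSC-class: 35Q20, 35Q31, 76P05, 82C40}

\section{Introduction}

When a gas is rarefied in only part of a flow, one would like to solve the Boltzmann equation there and the Euler system elsewhere. One must then say what the two models exchange at their interface. Most numerical methods match half-fluxes, see Bourgat, Le Tallec, Perthame and Qiu \cite{BLPQ}. If the gas reaching the interface is out of equilibrium, asymptotic analysis predicts instead a layer governed by the steady Boltzmann equation in a half-space, the Milne problem. See Golse \cite{Go} and Klar \cite{Kl}.

Vasseur \cite{V} proved this prediction for a scalar nonlinear model. He let the Knudsen number jump from $1$ to $\eps$ in the Perthame--Tadmor equation and obtained in the limit, for two classes of data, a kinetic equation coupled to the Burgers equation by a Milne problem. That model was a substitute for the Boltzmann equation. Here we derive the coupling for the Boltzmann equation itself.

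Fix $\ell>0$. Let $x=(x_1,x')\in\T=(\R/(1+\ell)\mathbb Z)\times(\R/\mathbb Z)^2$ and $v=(v_1,v_2,v_3)\in\R^3$. The kinetic zone is $\OK=\{-\ell<x_1<0\}$ and the fluid zone is $\OF=\{0<x_1<1\}$. We study
\begin{equation}\label{B}
\dt F_\eps+v\cdot\nabla_xF_\eps=\alpha_\eps(x)\,Q(F_\eps,F_\eps),\qquad F_\eps(t=0)=F^0,
\end{equation}
where $\alpha_\eps=1$ on $\OK$, $\alpha_\eps=1/\eps$ on $\OF$, and
\[
Q(F,R)=\frac12\int_{\R^3}\!\int_{S^2}|v-v_*|\,(F'R'_*+R'F'_*-FR_*-RF_*)\,dn\,dv_*,
\]
with $v',v'_*=\frac12(v+v_*\pm|v-v_*|n)$. Let $\psi=(1,v,|v|^2)$. We fix a Maxwellian $\mu$ and write the nearby ones as $M_V=\mu e^{V\cdot\psi}$, $V\in\R^5$. Their normal fluxes are $\Phi(V)=\int v_1\psi M_V\,dv$.

The interfaces are $x_1=i$ for $i=0,1$, and $n_0=1$, $n_1=-1$ give the direction of the fluid. The limit problem consists of the compressible Euler system for $V(t,x)$,
\begin{equation}\label{fluid}
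\left\{\begin{array}{l}
\dt\int\psi M_V\,dv+{\rm div}_x\int v\otimes\psi\, M_V\,dv=0\quad\mbox{in }\OF,\\[2mm]
\int\psi M_V\,dv=\int\psi F^0\,dv\quad\mbox{at }t=0,
\end{array}\right.
\end{equation}
the Boltzmann equation for $f(t,x,v)$,
\begin{equation}\label{kin}
\left\{\begin{array}{l}
\dt f+v\cdot\nabla_xf=Q(f,f)\quad\mbox{in }\OK,\qquad f(t=0)=F^0,\\[2mm]
f|_{x_1=i}=B_i|_{y=0}\quad\mbox{for }n_iv_1<0,
\end{array}\right.
\end{equation}
and two Milne problems for $B_i(t,x',y,v)$,
\begin{equation}\label{layer}
\left\{\begin{array}{l}
n_iv_1\dy B_i=Q(B_i,B_i)\quad\mbox{for }y>0,\\[2mm]
B_i|_{y=0}=f|_{x_1=i}\quad\mbox{for }n_iv_1>0,\\[2mm]
\int v_1\psi B_i\,dv=\Phi(V|_{x_1=i}).
\end{array}\right.
\end{equation}
The boundary conditions of the Euler system are the solvability conditions of (\ref{layer}). The amplitude of the layers does not vanish with $\eps$.

To our knowledge, earlier proofs of such couplings concern linear equations or have a scalar fluid equation. Besides \cite{Kl,V}, see Golse, Jin and Levermore \cite{GJL} for linear transport, Coquel, Jin, Liu and Wang \cite{CJLW} for the Jin--Xin model, and Huang, Li and Zhou \cite{HLZ} for linear relaxation systems. Chen, Li and Lu \cite{CLL} treat nonlinear gas dynamics numerically and point out the absence of a theory. The Milne problem alone was solved by Coron, Golse and Sulem \cite{CGS} in the linear case, and by Ukai, Yang and Yu \cite{UYY} near a Maxwellian; see also \cite{JLWY}. With a single Knudsen number, the Euler limit for smooth flows is known on bounded time intervals, without boundary (Caflisch \cite{Ca}) and with reflecting walls \cite{GHW,JLT}. For planar Riemann solutions see \cite{CKK}.

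Our proof rests on bounds for (\ref{B}) which are uniform in both $\eps$ and $t$. It has three ingredients. First, we define the local Maxwellian of $F_\eps$ by its normal fluxes, and not by its densities as in \cite{LYY}. This Maxwellian remains Lipschitz across the layers. Second, we prove an energy estimate whose weight is this Maxwellian, truncated at velocities which grow with the distance to $\OK$. (Weights mixing $x$ and $v$ were used for steady layers in \cite{CLY}.) The layers produce terms of size $1/\eps$, which we absorb by a Hardy inequality, as for viscous layers \cite{GG}. Third, we show that the kinetic zone damps the whole flow at a rate independent of $\eps$. Sound waves can be trapped in $\OF$, and the estimate loses derivatives, as for waves damped in a strip \cite{BH}. We handle the loss with the two-tier energy method of Guo and Tice \cite{GT} and a decay iteration in the manner of \cite{DR}.

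\section{Statement of the results}

Let $\bar u$ be the mean velocity of $\mu$, $\bar T$ its temperature, and $\bar c=\sqrt{5\bar T/3}$. We assume throughout that
\begin{equation}\label{nonchar}
\bar u_1\notin\{-\bar c,\,0,\,\bar c\}.
\end{equation}
Subsonic and supersonic flows are both allowed. We consider initial values $F^0\geq0$ such that
\begin{equation}\label{data}
\begin{array}{l}
|\partial_x^\gamma(F^0-\mu)|\leq\delta_0\,\mu^{4/5}\ \mbox{ for }|\gamma|\leq m,\qquad\int_\T\int\psi(F^0-\mu)\,dv\,dx=0,\\[2mm]
\mbox{near each interface, $F^0$ is a Maxwellian independent of $x$.}
\end{array}
\end{equation}
The integral condition says that $\mu$ is the equilibrium selected by the conservation laws. The last condition gives compatibility at $t=0$. Elsewhere $F^0$ need not be a local Maxwellian.

For functions of $v$ we put
\[
\|R\|=\sup_v\mu^{-3/4}|R|,\qquad|R|_*^2=\int R^2\mu^{-1/2}\,dv .
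\]
Given a nonincreasing function $\lambda(t)$, we say that a solution of (\ref{fluid})--(\ref{layer}) has {\it size} $\lambda(t)$ if, almost everywhere and for $i=0,1$,
\[
\|f-\mu\|+\|\nabla_{t,x'}f\|+\|B_i-\mu\|+\|\nabla_{t,x'}B_i\|+|V|+|\nabla_{t,x}V|\leq\lambda(t).
\]
The equations then give traces of $f$ and $B_i$ for $v_1\neq0$. Our first result concerns the limit problem.

\begin{theo}\label{thlimit}
There are an integer $m$ and constants $\delta_*,\delta_1,\sigma,C>0$, depending only on $\mu$ and $\ell$, with the following property. If $F^0$ satisfies (\ref{data}) with $\delta_0\leq\delta_*$, then (\ref{fluid})--(\ref{layer}) has a solution on $[0,\infty)$ of size $C\delta_0(1+t)^{-3/2}$, with $f,B_i\geq0$. Every solution of size $\delta_1$ on an interval $[0,T]$ coincides with it.
\end{theo}

In particular the Euler flow is Lipschitz for all time. Without the kinetic zone this is false, since periodic acoustic simple waves of any amplitude break. The main result is the following.

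\begin{theo}\label{thmain}
Under the same assumptions, for $0<\eps\leq1/4$, problem (\ref{B}) has a global solution $F_\eps\geq0$, unique among those with $\|F_\eps-\mu\|\leq\delta_1$. For every $t\geq0$,
\begin{equation}\label{decay}
\sup_x\|F_\eps(t,x)-\mu\|\leq C\delta_0(1+t)^{-3/2},
\end{equation}
\begin{equation}\label{rate}
\int_{\OK}|F_\eps-f|_*^2(t)\,dx+\int_{\OF}|F_\eps-M_V|_*^2(t)\,dx\leq C\big(\eps+e^{-2\sigma t/\eps}\big).
\end{equation}
The layers converge as well: for $t\geq C\eps\log(1/\eps)$ and $i=0,1$,
\begin{equation}\label{ratelayer}
\int_t^{t+1}\!\!\int\!\!\int_0^{1/(4\eps)}\!e^{-\sigma y}\,|F_\eps(t',i+n_i\eps y,x')-B_i(t',x',y)|_*^2\,dy\,dx'\,dt'\leq C\eps .
\end{equation}
There are arbitrarily small data for which the term $\eps$ in (\ref{rate}) cannot be replaced by $o(\eps)$.
\end{theo}

We next describe the conditions contained in (\ref{layer}). Put
\[
A=\int\psi\otimes\psi\,\mu\,dv,\qquad J=D\Phi(0)=\int v_1\,\psi\otimes\psi\,\mu\,dv .
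\]
The eigenvalues of $A^{-1}J$ are the characteristic speeds $\bar u_1\pm\bar c$ and $\bar u_1$ (three times). So $J$ is invertible by (\ref{nonchar}), and $\Phi$ is a diffeomorphism near $0$. Let $\Pi_\pm$ be the positive and negative spectral projections of $J$. We write $\jv=(1+|v|^2)^{1/2}$ and, for a positive function $G(v)$,
\[
|R|_G^2=\int\frac{R^2}{G}\,dv,\qquad|R|_{G,\pm}^2=\int\jv^{\pm1}\frac{R^2}{G}\,dv .
\]

\begin{prop}\label{prlayer}
There are $\delta,\sigma,C>0$ such that the following holds. Let $B$ solve $v_1\dy B=Q(B,B)$ for $y>0$, with $\|B-\mu\|\leq\lambda\leq\delta$. Define $V$ by $\Phi(V)=\int v_1\psi B\,dv$ and put $b=B-M_V$. Then
\begin{equation}\label{l1}
\int_0^\infty e^{\sigma y}|b|_{\mu,+}^2\,dy\leq C\lambda^2 .
\end{equation}
If $\tilde B$ is another such solution and $\Delta=(B-\tilde B)|_{y=0}$, then
\begin{equation}\label{l2}
\begin{split}
\int_0^\infty e^{\sigma y}|b-\tilde b|_{\mu,+}^2\,dy&+\int_{v_1<0}|v_1|\frac{\Delta^2}\mu\,dv+|\Pi_+(V-\tilde V)|^2\\
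&\leq C\int_{v_1>0}v_1\frac{\Delta^2}\mu\,dv+C|\Pi_-(V-\tilde V)|^2 .
\end{split}
\end{equation}
The same holds with $v_1$ replaced by $-v_1$ and $\Pi_\pm$ exchanged.
\end{prop}

Thus the particles and the fluid waves which arrive at an interface determine those which leave it. At $x_1=0$ the number of conditions imposed on the fluid is the rank of $\Pi_+$, namely $0$, $1$, $4$ or $5$, in agreement with \cite{CGS,UYY}.

Our results are restricted to small data and flat interfaces. No shock forms, so they do not include the analysis of shocks made in \cite{V} for the scalar model. Some condition like (\ref{nonchar}) is needed for the decay: if $\bar u_1=0$, a density variation $\rho(x_1)$ supported in $\OF$, at constant pressure and velocity, is a steady solution of (\ref{fluid})--(\ref{layer}).

\section{Preliminary results}\label{secprel}

We write $\alpha=\alpha_\eps$. The constants $c,C$ depend only on $\mu$ and $\ell$. So do the small constants $\sigma$ and $\delta$, which are reduced finitely many times, $\sigma$ being fixed first. The symbol $\db$ always denotes a derivative in $(t,x_2,x_3)$; it commutes with $\alpha$. A function $Z$ {\it has no flux} if $\int v_1\psi Z\,dv=0$. We also use the norms
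\[
\|R\|_q=\sup_v\mu^{-q}|R|,\qquad\|S\|_q'=\|S/\jv\|_q,\qquad|R|_\flat=\|v_1R\|_{L^2(dv)},
\]
for $3/4\leq q\leq4/5$. The index $q=3/4$ is omitted.

We recall some classical facts \cite[Ch.~3 and 7]{CIP}. One has $\int\psi\,Q(F,R)\,dv=0$ and $Q(M_V,M_V)=0$. One has $2Q(\mu,R)=\K R-\nu R$ with $c\jv\leq\nu\leq C\jv$, and
\begin{equation}\label{gap}
-\int2Q(\mu,R)\frac R\mu\,dv\geq c\,|R^\perp|_{\mu,+}^2,
\end{equation}
where $R=\mu\,p\cdot\psi+R^\perp$ with $p\in\R^5$ and $\int\psi R^\perp dv=0$. The kernel $k_q$ of $\mu^{-q}\K\mu^q$ is continuous off the diagonal and satisfies (see \cite[Lemma 3]{Guo} and its proof)
\begin{equation}\label{kernel}
|k_q(v,v_*)|\leq C\frac{e^{-c|v-v_*|^2}}{|v-v_*|},\qquad\int|k_q(v,v_*)|\,dv_*\leq\frac C{\jv}.
\end{equation}

\begin{lemm}\label{lesup}
We have $\|Q(F,R)\|_q'\leq C\|F\|_q\|R\|_q$. Let $\alpha(x)\geq1$ be any bounded function and $R$ a solution, bounded in $\|\cdot\|_q$, of $\dt R+v\cdot\nabla_xR=\alpha(2Q(\mu,R)+S)$. Then for every $\eta>0$,
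\begin{equation}\label{duh}
\sup_x\|R(t)\|_q\leq e^{-ct}\sup_x\|R(0)\|_q+\sup_{t'\leq t,\,x}e^{-c(t-t')}\big(\eta\|R\|_q+C_\eta|R|_\flat+C\|S\|_q'\big).
\end{equation}
\end{lemm}
\noindent{\bf Proof.} The first bound follows from $\mu'\mu'_*=\mu\mu_*$. By (\ref{kernel}), the regions $|v|\geq n$, $|v-v_*|\notin[1/n,n]$ and $|v_{*1}|\leq1/n$ contribute at most $\eta\|R\|_q$ to $\|\K R\|_q$ when $n$ is large. The rest contributes at most $C_n|R|_\flat$. Now integrate $(\dt+v\cdot\nabla_x+\alpha\nu)R=\alpha(\K R+S)$ along characteristics, and use $\alpha\nu\geq2c$ and $\int_0^t\alpha\nu\exp(-\frac12\int_{t'}^t\alpha\nu)\,dt'\leq2$. \qed

The same integral formula gives the theory of (\ref{B}) at fixed $\eps$. If $\|F(t_0)-\mu\|\leq\delta$, a contraction argument gives a unique small solution on $[t_0,t_0+c\eps]$, whose distance to $\mu$ at most doubles. The usual gain--loss iteration shows that it stays nonnegative. For data (\ref{data}), the values of $\db F$ at $t=0$ computed from the equation, $1\leq|\beta|\leq m$, vanish near the interfaces and are bounded in $\|\cdot\|$. By induction on $|\beta|$, Gronwall's lemma applied to difference quotients then bounds $\|\db F\|$ for $|\beta|\leq m$, with constants depending on $\eps$, on every bounded time interval where $\|F-\mu\|\leq\delta$. This regularity justifies the computations below.

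We call $G=\mu e^\varphi$ a {\it $\lambda$-weight} if
\[
|\varphi(v)|\leq\lambda\jv^2,\qquad|\varphi(v)-\varphi(w)|\leq\lambda|\psi(v)-\psi(w)| .
\]
For small $\lambda$ we have
\begin{equation}\label{norms}
|R|_\flat+|R|_*\leq C|R|_{G,-},\qquad|R|_{G,+}\leq C\|R\|',\qquad|R|^2_{G,+}\leq C\|R\|\,|R|_\mu .
\end{equation}

\begin{lemm}\label{leweight}
If $G$ is a $\delta$-weight, then $|Q(F,R)|_{G,-}\leq C\|F\|\,|R|_{G,+}$. If moreover $Z$ has no flux, then
\begin{equation}\label{coerc}
-\int2Q(\mu,Z)\frac ZG\,dv\geq c\,|Z|_{G,+}^2 .
\end{equation}
\end{lemm}
\noindent{\bf Proof.} Write $R=\sqrt G\,h$ and test $Q(F,R)$ against $g/\sqrt G$. The two gain terms are equal, by the change $n\to-n$. Since $\psi(v)-\psi(v')=\psi(v'_*)-\psi(v_*)$,
\[
\sqrt{G'/G}\;|F'_*|\leq\|F\|\,\mu_*^{1/2}(\mu'_*)^{1/4}e^{\delta|\psi(v_*)-\psi(v'_*)|/2}\leq C\|F\|(\mu_*\mu'_*)^{1/8}.
\]
The Cauchy--Schwarz inequality and the exchange of pre- and post-collisional velocities bound the gain terms by $C\|F\|\,\|\jv^{1/2}h\|_{L^2}\|\jv^{1/2}g\|_{L^2}$. The loss terms satisfy the same bound directly.

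Now let $Z=\sqrt G\,h$ and $\tilde Z=\sqrt\mu\,h$. The same computation, with $|e^a-1|\leq|a|e^{|a|}$, shows that the left side of (\ref{coerc}) differs by at most $C\delta|Z|^2_{G,+}$ from the left side of (\ref{gap}) for $\tilde Z$. Write $\tilde Z=\mu\,p\cdot\psi+\tilde Z^\perp$. Since $Z$ has no flux, $|\int v_1\psi\tilde Z\,dv|\leq C\delta|Z|_G$. Hence $|Jp|\leq C\delta|Z|_G+C|\tilde Z^\perp|_\mu$. As $J$ is invertible, $|Z|_{G,+}=|\tilde Z|_{\mu,+}\leq C|\tilde Z^\perp|_{\mu,+}$, and (\ref{gap}) gives the result. \qed

\section{Study of the layer}

\noindent{\bf Proof of Proposition \ref{prlayer}.} The fluxes of $B$ do not depend on $y$, so $V$ is constant and $b$ has no flux. Put $d=b-\tilde b$ and $p=V-\tilde V$. Then
\[
v_1\dy d=2Q(\mu,d)+Q\big(2(M_{\tilde V}-\mu)+b+\tilde b,\,d\big)+2Q(M_V-M_{\tilde V},b).
\]
By Lemma \ref{leweight}, the function $e(y)=\int v_1d^2\mu^{-1}dv$ satisfies
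\begin{equation}\label{ode}
e'\leq-2c|d|_{\mu,+}^2+C|p|^2|b|_{\mu,+}^2,\qquad|e|\leq|d|^2_{\mu,+}.
\end{equation}
First take $\tilde B=M_V$, so that $d=b$ and $p=0$. Then $e'\leq-2c|e|$ and $e$ is bounded, which forces $e\geq0$. For $\sigma\leq c$, integrating $(e^{\sigma y}e)'\leq-ce^{\sigma y}|b|_{\mu,+}^2$ gives (\ref{l1}).

In the general case $e^{\sigma y}e$ is now known to be integrable, and (\ref{ode}) gives
\[
c\int_0^\infty e^{\sigma y}|d|_{\mu,+}^2\,dy\leq e(0)+C\delta^2|p|^2 .
\]
We have $\Delta=d(0)+\mu\,p\cdot\psi+\varrho$ with $\|\varrho\|\leq C\delta|p|$. Since $d$ has no flux,
\[
e(0)+p\cdot Jp=\int v_1\frac{(\Delta-\varrho)^2}\mu\,dv\leq\int(v_1+C\delta|v_1|)\frac{\Delta^2}\mu\,dv+C\delta|p|^2 .
\]
These two inequalities give (\ref{l2}) for small $\delta$. \qed

We also need to confine the layers at fixed $\eps$. Define on $\T$
\[
y=\eps^{-1}{\rm dist}(x,\OK),\qquad\varpi=e^{-\sigma y}+\eps,\qquad\omega=1+\alpha e^{-\sigma y}.
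\]
Note that $1+y\leq\alpha$, $\alpha^{-1}\leq\varpi$, and $\alpha\varpi^2\leq2\omega\leq4\alpha$.

\begin{lemm}\label{leconf}
Let $Z(x_1,v)$ be $(1+\ell)$-periodic, bounded in $\|\cdot\|$, and have no flux. Assume that
\[
v_1\partial_1Z=\alpha\big(2Q(\mu+H,Z)+S\big),\qquad\|H\|\leq\delta,\qquad\|S\|'\leq a\varpi .
\]
Then $\|Z\|\leq Ca\varpi$.
\end{lemm}
\noindent{\bf Proof.} In the variable $z=\int_0^{x_1}\alpha\in\R$ we have $|\partial_z\varpi|\leq\sigma\varpi$. So $R=Z/\varpi$ solves $v_1\partial_zR=2Q(\mu,R)+S_1$, with
\[
|S_1|_{\mu,-}\leq C(\delta+\sigma)|R|_{\mu,+}+Ca,\qquad\|S_1\|'\leq C(\delta+\sigma)\|R\|+a .
\]
By (\ref{coerc}), $\partial_z\int v_1R^2\mu^{-1}dv\leq-c|R|_{\mu,+}^2+Ca^2$. Multiplying by $e^{-c|z-z_0|/2}$ and integrating, we get $\int_{z_0}^{z_0+1}|R|^2_{\mu,+}dz\leq Ca^2$ for every $z_0$. The equation then bounds $v_1R$ by $Ca$ in $H^1(z_0,z_0+1;L^2(dv))$. Hence $|R|_\flat\leq Ca$ everywhere. We conclude by applying (\ref{duh}) to the steady solution $R$, with $\eta$ small and $t\to\infty$. \qed

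\section{Estimates uniform in the Knudsen number}

\subsection{The energy estimate}

Let $I=(t_0,t_1)$ have length at most $1$ and let $0<\lambda\leq\delta$. We consider $\M(t,x,v)=\mu e^\varphi$ such that, on $I\times\T$,
\begin{equation}\label{adm}
\M(t,x,\cdot)\mbox{ is a $\lambda$-weight},\qquad|\nabla_{t,x}\varphi|\leq\lambda\jv^2 .
\end{equation}
Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
G=\mu\exp\Big(\chi\Big(\frac{\jv^2}{1+y}\Big)\varphi\Big).
\]
This is a $C\lambda$-weight, because the cutoff is $C/(1+y)$-Lipschitz as a function of $|v|^2$, and $|\varphi|\leq2\lambda(1+y)$ on its support. We abbreviate $|\cdot|_{G,\pm}$ to $|\cdot|_\pm$. Since $\int v_1\psi\otimes\psi\,\M\,dv=J+O(\lambda)$, every $R$ has a unique decomposition
\begin{equation}\label{dec}
R=\M\,p\cdot\psi+Z,\qquad p\in\R^5,\quad Z\mbox{ has no flux}.
\end{equation}
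The norm $|R|_G$ is equivalent to $|p|+|Z|_G$, and $|R|_+$ is equivalent to $|p|+|Z|_+$.

\begin{prop}\label{prenergy}
Let $R$ be bounded in $\|\cdot\|$, be decomposed as in (\ref{dec}), and satisfy
\[
\dt R+v\cdot\nabla_xR=\alpha\big(2Q(\mu,Z)+S\big)+\tilde S,\qquad\int\psi S\,dv=0 .
\]
With double integrals over $I\times\T$, put
\[
E(t)=\int_\T|R|_G^2,\quad D=\iint\alpha|Z|_+^2,\quad Y=\iint\omega|R|_+^2,\quad\Sigma=\iint\big(\alpha|S|_-^2+\lambda^{-1}|\tilde S|_-^2\big).
\]
Then
\begin{equation}\label{energy}
\sup_IE+D+Y\leq C(E(t_0)+\Sigma),\qquad E(t_1)+cD\leq(1+C\lambda)E(t_0)+C\Sigma .
\end{equation}
\end{prop}
\noindent{\bf Proof.} {\it (i) Energy inequality.} Multiply the equation by $2R/G$ and integrate. The weight is Lipschitz in $x$, so there is no interface term. Against the collision terms, which are orthogonal to $\psi$, we may replace $R$ by $Z+(\M-G)\,p\cdot\psi$. As $\M=G$ for $\jv^2\leq1+y$, the Gaussian decay of $\mu$ gives
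\[
|(\M-G)\,p\cdot\psi|_+^2\leq C\lambda^2e^{-\sigma y}|p|^2 .
\]
The derivatives of the weight satisfy
\[
|(\dt+v\cdot\nabla_x)\log G|\leq C\lambda\jv^3\,{\bf1}_{\{\jv^2\leq2(1+y)\}}+C\lambda\alpha\jv\,{\bf1}_{\{\jv^2\geq1+y\}} .
\]
This is at most $C\lambda\alpha\jv$, so its integral against $Z^2/G$ is at most $C\lambda\alpha|Z|_+^2$. Its integral against $(\M\,p\cdot\psi)^2/G$ is at most $C\lambda\omega|p|^2$. Lemma \ref{leweight} and Young's inequality now give
\begin{equation}\label{en1}
E(t)+c\int_{t_0}^t\!\int_\T\alpha|Z|_+^2\leq E(t_0)+C\lambda Y+C\Sigma .
\end{equation}
Put $\Theta=\sup_IE+D+\Sigma$. If $Y\leq C\Theta$, then (\ref{energy}) follows from (\ref{en1}) for small $\lambda$. So it remains to prove
\begin{equation}\label{hardy}
\int_I\int_{\OF}\alpha e^{-\sigma y}|p|^2\leq C\Theta .
\end{equation}

\step{(ii) The first mean free paths.} Let $O$ be the unit ball centered at $(2,0,0)$ and $\Hi=L^2(O)$. On $O$ put $r=R/\M=p\cdot\psi+w$, where $w=Z/\M$, and $h=(\dt+v\cdot\nabla_x)r$. The equation and Lemma \ref{leweight} give
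\[
\iint\big(\alpha\|w\|_\Hi^2+\alpha^{-1}\|h\|_\Hi^2\big)\leq C\Theta .
\]
Since $1\leq v_1\leq3$ on $O$, the function $e(x_1)=\int_I\int\int_Ov_1r^2\,dv\,dx'dt$ satisfies $\int_{-\ell}^0e\,dx_1\leq C\Theta$ and
\[
|e'|\leq\alpha e+\int_I\!\int\alpha^{-1}\|h\|_\Hi^2\,dx'dt+\int\big(\|r(t_0)\|_\Hi^2+\|r(t_1)\|_\Hi^2\big)\,dx' .
\]
The set $\{y\leq2\}$ is an arc in $x_1$, on which $\int\alpha\,dx_1=\ell+4$. By Gronwall's lemma, $e\leq C\Theta$ there.

Let $d(t,x_1)$ be the distance to the complement of the rectangle $I\times(0,1)$. We have $|p|\leq C(\|r\|_\Hi+\|w\|_\Hi)$. Using the bound on $e$ near $x_1=0,1$, and the bound on $E$ near $t=t_0,t_1$, we obtain
\begin{equation}\label{frame}
\iint_{\{0<d\leq2\eps\}}\big(\|r\|_\Hi^2+|p|^2\big)\leq C\eps\Theta .
\end{equation}

\step{(iii) A gradient bound.} Let $\zeta=\min(1,(d/\eps-1)_+)$, and regard $\zeta r$ as a function of $(t,x)\in\R^2\times(\R/\mathbb Z)^2$. By (\ref{frame}), $h^\sharp=(\dt+v\cdot\nabla_x)(\zeta r)$ satisfies $\eps\iint\|h^\sharp\|_\Hi^2\leq C\Theta$. A product of nonzero polynomials is nonzero, so by homogeneity
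\[
\|(\tau+\xi\cdot v)\,a\cdot\psi\|_\Hi\geq c\,|\Xi|\,|a|\qquad\mbox{for }\Xi=(\tau,\xi)\in\R^4,\ a\in\mathbb C^5 .
\]
Taking the Fourier transform in $(t,x)$, we deduce
\[
|\widehat{\zeta p}|\leq C\|\widehat{\zeta w}\|_\Hi+C|\Xi|^{-1}\|\widehat{h^\sharp}\|_\Hi .
\]
Let $P=\rho_\eps*(\zeta p)$, where $\rho_\eps$ is a standard mollifier in $(t,x)$ of radius $\eps$. Since $\eps|\Xi||\hat\rho(\eps\Xi)|+|1-\hat\rho(\eps\Xi)|\leq C\min(1,\eps|\Xi|)$, Plancherel's theorem and (\ref{frame}) give
\[
\int_I\int_{\OF}\big(\eps|\partial_1P|^2+\eps^{-1}|p-P|^2\big)\leq C\Theta .
\]
Finally $P$ vanishes at $x_1=0,1$, so $|P|^2\leq\eps y\int_0^1|\partial_1P|^2dx_1$. As $\int_0^1\alpha ye^{-\sigma y}dx_1\leq C$, (\ref{hardy}) follows. \qed

\subsection{Damping by the kinetic zone}

The next lemma involves the collision term only in $\OK$. This is why the decay will not depend on $\eps$.

\begin{lemm}\label{leobs}
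Let $\dt R+v\cdot\nabla_xR=S$ on $(t_0,T)\times\T$, with $\int\psi S\,dv=0$ and $\int_\T\int\psi R\,dv\,dx=0$. Write $R=\mu\,p\cdot\psi+W$, where $W$ has no flux. Then, with $C$ independent of $t_0$ and $T$,
\[
\int_{t_0}^T\!\!\int_\T|p|^2\leq C\sum_{|\beta|\leq5}\Big(\int_{t_0}^T\!\!\int_\T|\db W|_*^2+\int_{t_0}^T\!\!\int_{\OK}|\db S|_*^2+\sup_{(t_0,T)}\int_\T|\db R|_*^2\Big).
\]
\end{lemm}
\noindent{\bf Proof.} We may assume $T-t_0>2$. Take $\theta\in C_c^\infty(t_0,T)$ equal to $1$ on $[t_0+1,T-1]$, with derivatives bounded independently of $t_0,T$. The last term on the right controls $(1-\theta)p$.

Let $\hat R,\hat p,\hat W,\hat S,\hat N$ be the Fourier transforms in $(t,x')$ of $\theta R,\theta p,\theta W,\theta S,\theta'R$. The dual variable is $\xi=(\tau,\xi_2,\xi_3)\in\R\times(2\pi\mathbb Z)^2$. Put
\[
e(\xi)^2=\int_{-\ell}^1\big(|\hat W|_*^2+|\hat N|_*^2\big)\,dx_1+\int_{-\ell}^0|\hat S|_*^2\,dx_1 .
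\]
By Plancherel's theorem it is enough to prove
\begin{equation}\label{res}
\sup_{x_1}|\hat p|\leq C(1+|\xi|)^5e(\xi).
\end{equation}
Since $W$ has no flux and $J$ is invertible, the five conservation laws form an ordinary differential system on the circle:
\begin{equation}\label{sys}
\partial_1\hat p=\mathcal A(\xi)\hat p+g,\qquad|\mathcal A(\xi)|\leq C|\xi|,\qquad\|g\|_{L^1}\leq C(1+|\xi|)e(\xi).
\end{equation}
The matrix $\mathcal A(\xi)$ does not depend on $x_1$.

\step{(i) Low frequencies.} Let $|\xi|\leq\eta<1$. Then $\xi_2=\xi_3=0$, and the vanishing of the total moments gives $|A\int\hat p\,dx_1|\leq Ce$. By (\ref{sys}), the oscillation of $\hat p$ is at most $C\eta\sup|\hat p|+Ce$. This proves (\ref{res}) if $\eta$ is small. We fix such an $\eta$.

\step{(ii) The kinetic zone for $|\xi|\geq\eta$.} We use the complex space $\Hi=L^2(O)$. Let $\Pi$ be the orthogonal projection on the span of $\psi$, and $b_\xi(v)=(\tau+\xi_2v_2+\xi_3v_3)/v_1$. For $\xi\neq0$ the level sets of $b_\xi$ lie in planes, so they are negligible. We claim that
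\begin{equation}\label{mix}
\int_{-\ell}^0\|(1-\Pi)e^{-ix_1b_\xi}u\|_\Hi^2\,dx_1\geq c\|u\|_\Hi^2\qquad\mbox{for }u\in\Hi,\ |\xi|\geq\eta .
\end{equation}
The left side equals $\ell\,(u-\mathcal T_\xi u,u)$, where $\mathcal T_\xi$ has the kernel
\[
\Pi(v,v_*)\,\frac1\ell\int_{-\ell}^0e^{ix_1(b_\xi(v)-b_\xi(v_*))}\,dx_1 .
\]
This operator is compact, $0\leq\mathcal T_\xi\leq1$, and it is continuous in $\xi$ for the Hilbert--Schmidt norm. If $|\xi|\to\infty$ and $\xi/|\xi|$ converges, then $|b_\xi(v)-b_\xi(v_*)|\to\infty$ almost everywhere. Hence $\|\mathcal T_\xi\|\to0$ as $|\xi|\to\infty$.

It remains to see that $1$ is not an eigenvalue. If $\mathcal T_\xi u=u$, then $e^{-ix_1b_\xi}u$ lies in the range of $\Pi$ for all $x_1\in[-\ell,0]$. By differentiation, so does $b_\xi^nu$ for every $n$. This range has finite dimension, so a nonzero polynomial in $b_\xi$ annihilates $u$, and $u=0$. This proves (\ref{mix}).

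On $O$, the function $r=\hat R/\mu$ solves $(\partial_1+ib_\xi)r=(\hat S+\hat N)/(v_1\mu)$. Thus
\[
\|r(x_1)-e^{-ix_1b_\xi}r(0)\|_\Hi\leq Ce\qquad\mbox{for }-\ell\leq x_1\leq0 .
\]
Since $(1-\Pi)r=(1-\Pi)(\hat W/\mu)$, (\ref{mix}) gives $\|r(0)\|_\Hi\leq Ce$. Hence $\|\hat p\|_{L^2(-\ell,0)}\leq Ce$, and there is a point $x_*$ with $|\hat p(x_*)|\leq Ce$.

\step{(iii) Propagation.} On $[x_*,x_*+1+\ell]$, periodicity gives control of $\hat p$ at both ends. Make $\mathcal A(\xi)$ upper triangular by a unitary change of basis. Integrate the $j$-th equation from the left end if its diagonal coefficient has nonpositive real part, and from the right end otherwise. We get
\[
\sup|\hat p_j|\leq|\hat p(x_*)|+\|g\|_{L^1}+C|\xi|\sum_{k>j}\sup|\hat p_k| .
\]
Taking $j=5,4,\dots,1$ in turn gives (\ref{res}). \qed

\subsection{Global bounds}

\begin{prop}\label{prglobal}
Let $F$ be a local solution of the equation in (\ref{B}), with the regularity described in Section \ref{secprel} for some $m\geq41$. Assume that $\int_\T\int\psi(F-\mu)\,dv\,dx=0$ and $\|\db(F-\mu)(0,x)\|\leq a$ for $|\beta|\leq40$. If $a$ is small, independently of $\eps$, then $F$ is global. Moreover, if we define $V$ and $Z$ by
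\[
\Phi(V)=\int v_1\psi F\,dv,\qquad Z=F-M_V,
\]
then
\begin{equation}\label{global}
\max_{|\beta|\leq21}\|\db(F-\mu)\|+|V|+|\nabla_{t,x}V|+\varpi^{-1}\|Z\|\leq Ca(1+t)^{-3/2}.
\end{equation}
\end{prop}
\noindent{\bf Proof.} Let $\Lambda(T)$ be the supremum of $(1+t)^{3/2}\|\db(F-\mu)\|$ over $t\leq T$, $x\in\T$ and $|\beta|\leq21$. It is continuous in $T$. We show that $\Lambda(T)\leq\delta$ implies $\Lambda(T)\leq Ca$, with $C$ independent of $\delta,T,\eps$. The result then follows by continuation and from (\ref{low}) below. We may assume $\Lambda(T)>0$. Put $\lambda(t)=\Lambda(T)(1+t)^{-3/2}$, $M=M_V$, and $\mathcal D=\dt+v_2\partial_2+v_3\partial_3$.

\step{(i) Structure of the solution.} By construction $Z$ has no flux, and
\begin{equation}\label{normal}
\partial_1\Phi(V)=-\int\psi\,\mathcal DF\,dv,\qquad v_1\partial_1Z=\alpha Q(2M+Z,Z)-\mathcal DF-v_1\partial_1M .
\end{equation}
It follows that
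\begin{equation}\label{low}
|\db V|+|\nabla_{t,x}\db V|\leq C\lambda,\qquad\|\db Z\|\leq C\lambda\varpi\qquad\mbox{for }|\beta|\leq20 .
\end{equation}
The bounds on $V$ come from its definition and the first equation. The bound on $\db Z$ follows by induction on $|\beta|$ from Lemma \ref{leconf}, at fixed $(t,x')$. Indeed $\alpha^{-1}\leq\varpi$, and each collision term which does not contain $\db Z$ contains a lower derivative of $Z$.

\step{(ii) The energies are almost decreasing.} We use Proposition \ref{prenergy} with $\M=M$, which satisfies (\ref{adm}) with constant $C\lambda(t_0)$. For $|\beta|\leq40$ put
\[
R_\beta=M\,\db V\cdot\psi+\db Z=\db(F-\mu)-\Gamma_\beta,\qquad\Gamma_\beta=\db(M-\mu)-M\,\db V\cdot\psi .
\]
The first expression is the decomposition (\ref{dec}). The function $R_\beta$ solves the equation of Proposition \ref{prenergy} with
\[
S_\beta=\db Q\big(2(M-\mu)+Z,Z\big),\qquad\tilde S_\beta=-(\dt+v\cdot\nabla_x)\Gamma_\beta .
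\]
Let $k\leq40$ and $r_k=\sum_{|\beta|\leq k}|R_\beta|_G$. In a product of derivatives of total order at most $41$, all factors but one have order at most $20$, and (\ref{low}) applies to them. So $Cr_k$ bounds $|\db V|$, $|\db Z|_G$ and $\|\db(M-\mu)\|$ for $|\beta|\leq k$. By (\ref{normal}) it also bounds $|\partial_1\db V|$ for $|\beta|\leq k-1$.

For $|\beta|\geq2$, $\Gamma_\beta/M$ is a sum of products of at least two derivatives of $V\cdot\psi$, each of order less than $|\beta|$. For $|\beta|=1$, $\Gamma_\beta=0$. Also $\tilde S_0=M(V\cdot\psi)(\dt+v\cdot\nabla_x)V\cdot\psi$. In each Leibniz term of $S_\beta$ we apply Lemma \ref{leweight}, with the norm $\|\cdot\|$ on a factor of order at most $20$. For $|\beta|\leq k$ this gives
\begin{equation}\label{sources}
|\tilde S_\beta|_-\leq C\lambda r_k,\qquad|S_\beta|_-\leq C\lambda\sum_{|\gamma|\leq k}\big(|\partial^\gamma Z|_++\varpi|R_\gamma|_+\big),
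\end{equation}
where $\partial^\gamma$ is again a derivative in $(t,x')$.

Let $E_k,D_k,Y_k,\Sigma_k$ be the sums over $|\beta|\leq k$ of the quantities in Proposition \ref{prenergy}. Since $\alpha\varpi^2\leq2\omega$, we have $\Sigma_k\leq C\lambda(t_0)(D_k+Y_k)$. So on each interval $I=(t_0,t_1)\subset(0,T)$ of length at most $1$,
\begin{equation}\label{window}
\sup_IE_k+D_k+Y_k\leq CE_k(t_0),\qquad E_k(t_1)+cD_k\leq(1+C\lambda(t_0))E_k(t_0).
\end{equation}
As $\sum_{n\geq0}\lambda(t+n)\leq C\delta$, iteration yields
\begin{equation}\label{mono}
\sup_{(t,T)}E_k+\sum_{|\beta|\leq k}\int_t^T\!\!\int_\T\alpha|\db Z|_+^2\leq CE_k(t)\leq Ca^2\qquad\mbox{for }k\leq40 .
\end{equation}

\step{(iii) Decay.} Put $P(V)=J^{-1}(\Phi(V)-\Phi(0))$ and $\Psi(V)=M_V-\mu-\mu P(V)\cdot\psi$. The map $P$ is a local diffeomorphism fixing $0$, and $\Psi$ vanishes to second order at $0$. For $|\beta|\leq k\leq35$, we apply Lemma \ref{leobs} on $(t,T)$ to
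\[
R=\db(F-\mu),\qquad p=\db P(V),\qquad W=\db(Z+\Psi(V)).
\]
For $|\gamma|\leq k+5$ we have $|\partial^\gamma\Psi(V)|_*\leq C\lambda r_{k+5}$. On $\OK$, (\ref{sources}) gives
\[
|\partial^\gamma Q(F,F)|_*\leq C\sum_{|\gamma'|\leq k+5}|\partial^{\gamma'}Z|_++C\lambda r_{k+5}.
\]
By (\ref{mono}) and $\int_0^\infty\lambda^2dt\leq C$, the right side in Lemma \ref{leobs} is at most $CE_{k+5}(t)$. Moreover $r_k\leq C\sum_{|\beta|\leq k}(|\db P(V)|+|\db Z|_G)$ by the chain rule. Hence
\[
\int_t^TE_k(t')\,dt'\leq CE_{k+5}(t).
\]
Using this on $(t/2,t)$ together with (\ref{mono}), we find $(1+t)E_k(t)\leq CE_{k+5}(t/2)$. Three applications give
\begin{equation}\label{E25}
E_{25}(t)\leq Ca^2(1+t)^{-3}.
\end{equation}

\step{(iv) Pointwise bounds.} Let $I=((t-1)_+,t)$, and let $\kappa$ be either $1$ or $\alpha$. Apply Sobolev's inequality in $t$, then in $x'$, then in $x_1$. For $u(t,x)$ with values in a Hilbert space we get
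\[
|u(t,x)|^2\leq C\,{\bf1}_{\{t\leq1\}}|u(0,x)|^2+C\sum_{|\gamma|\leq3}\int_I\!\int_\T\big(\kappa|\partial^\gamma u|^2+\kappa^{-1}|\partial_1\partial^\gamma u|^2\big).
\]
For $|\beta|\leq21$, take $u=\db V$ with $\kappa=1$, and $u=v_1\db Z\in L^2(dv)$ with $\kappa=\alpha$. By (\ref{normal}), (\ref{sources}) and (\ref{window}), the integrals are at most $CE_{25}((t-1)_+)$. So (\ref{E25}) gives
\[
|\db(F-\mu)|_\flat\leq Ca(1+t)^{-3/2}\qquad\mbox{for }|\beta|\leq21 .
\]
Finally apply (\ref{duh}) to $R=\db(F-\mu)$, with $S=\db Q(F-\mu,F-\mu)$ and $\|S\|'\leq C\lambda^2$. We obtain $\Lambda\leq C_\eta a+C\eta\Lambda+C\Lambda^2$. For $\eta$ and $\delta$ small, $\Lambda\leq Ca$. \qed

\subsection{The initial layer}

At $t=0$ the time derivatives of $F_\eps$ are not uniformly bounded. We show that they become so at time
\[
t_\eps=\eps s_\eps,\qquad s_\eps=\frac{41}\sigma\log\frac1\eps .
\]
We use an expansion in the fast time, in the spirit of Grad \cite{Gr}. Define $V^0$ on $\OF$ by $\int\psi M_{V^0}\,dv=\int\psi F^0\,dv$.

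\begin{prop}\label{prinitial}
If $m$ is large and $\delta_0$ is small, then $F_\eps$ exists on $[0,t_\eps]$. On this interval $\|F_\eps-\mu\|\leq C\delta_0$ and
\[
\|F_\eps-F^0\|\leq Ct_\eps\ \mbox{ in }\OK,\qquad\|F_\eps-M_{V^0}\|\leq C(t_\eps+e^{-\sigma t/\eps})\ \mbox{ in }\OF .
\]
Moreover $\|\db(F_\eps-\mu)(t_\eps,x)\|\leq C\delta_0$ for $|\beta|\leq40$.
\end{prop}
\noindent{\bf Proof.} With $s=t/\eps$, the equation reads $\ds F+\eps v\cdot\nabla_xF=\eps\alpha Q(F,F)$. We approximate its solution by $F^{\rm in}=\sum_{n=0}^N\eps^nF_n(s,x,v)$, where $F_0(0)=F^0$ and $F_n(0)=0$ for $n\geq1$. The integer $N$ is chosen below, and $m=N+42$.

\step{(i) The expansion.} In $\OK$ we let $F^{\rm in}$ be the Taylor polynomial in $t$ given by the equation. Then $F_n$ is a multiple of $s^n$. In $\OF$ we solve $\ds F_0=Q(F_0,F_0)$ and
\begin{equation}\label{Fn}
\ds F_n-2Q(F_0,F_n)=-v\cdot\nabla_xF_{n-1}+\sum_{0<j<n}Q(F_j,F_{n-j}).
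\end{equation}
Near the interfaces $F_0=F^0$ and the other terms vanish, so $F^{\rm in}$ has no jump.

Suppose $\ds R=2Q(\mu+H(s),R)$ with $\|H\|_{4/5}\leq\delta$ and $\int\psi R\,dv=0$. Then $|R|_\mu$ decays exponentially by (\ref{gap}) and Lemma \ref{leweight}. By (\ref{duh}),
\begin{equation}\label{semi}
\|R(s)\|_q\leq Ce^{-\sigma(s-s')}\|R(s')\|_q\qquad\mbox{for }s\geq s',\ 3/4\leq q\leq4/5 .
\end{equation}
Write $M=M_{V^0}$. Since $\ds(F_0-M)=Q(F_0+M,F_0-M)$, the function $F_0$ is global and $\|F_0-M\|_{4/5}\leq C\delta_0e^{-\sigma s}$.

Let $\Cl_n$ be the class of sums of a polynomial in $s$ of degree at most $n$, with coefficients $O(\delta_0)$, and a remainder $O(\delta_0(1+s)^Ce^{-\sigma s})$. These bounds are meant uniformly in $x$, in each norm $\|\cdot\|_q$ with $q<4/5$. Multiplication by $v$ preserves $\Cl_n$, and $Q(\Cl_j,\Cl_k)\subset\Cl_{j+k}$. By (\ref{semi}) and Duhamel's formula, $F_0-\mu$ and its $x$-derivatives of order at most $m$ belong to $\Cl_0$.

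We claim that $\partial_x^\gamma F_n\in\Cl_n$ for $n\geq1$ and $n+|\gamma|\leq m$. By induction on $n$ and $|\gamma|$, $U=\partial_x^\gamma F_n$ solves $\ds U-2Q(F_0,U)=S$ with $S\in\Cl_n$ and $\int\psi S\,dv\in\Cl_{n-1}$. Write $U=M\,p\cdot\psi+R$ with $\int\psi R\,dv=0$. Then $p$ and $\ds p$ belong to $\Cl_n$. Since $Q(M,M\,p\cdot\psi)=0$, we have $\ds R-2Q(F_0,R)=S_1$, where $S_1\in\Cl_n$ has zero moments. Let $S_2$ be the polynomial part of $S_1$, and $\mathcal L=2Q(M,\cdot)$. By (\ref{semi}),
\[
R_2(s)=\int_0^\infty e^{s'\mathcal L}S_2(s-s')\,ds'
\]
is a polynomial of degree at most $n$, and it solves $\ds R_2-\mathcal LR_2=S_2$. The difference $R-R_2$ has the source $S_1-S_2+2Q(F_0-M,R_2)$, which is a remainder. So $R-R_2$ is a remainder by (\ref{semi}), and the claim holds.

By the equations, the $s$-derivatives of $F_n$ also belong to $\bigcup_k\Cl_k$, each of them using at most one $x$-derivative of the data. The derivative of a remainder cannot have a nonzero polynomial part. Hence the derivatives of the remainders are remainders.

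It follows that, for $s\leq s_\eps$, $F^{\rm in}-\mu$ and its $(s,x')$-derivatives up to order $40$ are $O(\delta_0)$, and $F^{\rm in}-F_0=O(t_\eps)$. Next, the polynomial part of $\dt^j(\eps^nF_n)$ is $O(\delta_0(\eps+t)^{n-j})$ if $j\leq n$, and zero otherwise. At $t=t_\eps$ its remainder is $O(\delta_0\eps^{41-j}s_\eps^C)$. So $F^{\rm in}$ satisfies all the conclusions of the proposition.

\step{(ii) The error.} The function $R=F_\eps-F^{\rm in}$ satisfies
\[
\ds R+\eps v\cdot\nabla_xR=\eps\alpha\,Q(2F^{\rm in}+R,R)+\Er,\qquad R(0)=0,
\]
where $\Er$ is a finite sum of terms in $\eps^n\Cl_n$ with $n>N$. For $s\leq s_\eps$ the derivatives of $\Er$ up to order $40$ are $O(\delta_0\eps^N)$, and so are those of $R$ at $s=0$.

Let $\varrho(s)$ be the supremum, up to time $s$, of the norms $\|\cdot\|$ of the $(s,x')$-derivatives of $R$ of order at most $40$. Let $C_0$ be the norm of $\K$; it does not depend on $N$. As long as $\varrho\leq\delta$, integration along characteristics and $\eps\alpha\leq1$ give
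\[
\varrho(s)\leq C_N\delta_0\eps^N(1+s)+C_0\int_0^s\varrho+(C_N\delta_0+C\delta)\varrho(s).
\]
Choose $N\geq42+82C_0/\sigma$, and then $\delta_0$ so small that the last coefficient is at most $1/2$. Gronwall's lemma gives $\varrho\leq C\delta_0\eps^{41}$ for $s\leq s_\eps$. For small $\delta_0$ the solution therefore reaches $t_\eps$, and $\|\db R\|\leq C\delta_0\eps$ for $|\beta|\leq40$ in the original variables. \qed

We now apply Proposition \ref{prglobal} from time $t_\eps$, which is bounded independently of $\eps$. It shows that $F_\eps$ is global and satisfies (\ref{decay}). For $t\geq t_\eps$ we have
\begin{equation}\label{Feps}
F_\eps=M_{V_\eps}+Z_\eps,\quad\mbox{with (\ref{global}) for $a=C\delta_0$.}
\end{equation}

\section{Well-posedness of the limit problem}

We first compare $F_\eps$ with an arbitrary small solution $(f,V,B_0,B_1)$ of the limit problem. Extend $V$ to $\OK$ by $\Phi(V)=\int v_1\psi f\,dv$. By the interface conditions and the conservation laws, $V$ is Lipschitz in $t$ and in $x\in\T$. Put $M^i=M_V|_{x_1=i}$ and $b_i=B_i-M^i$. We define
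\[
F^a=f\ \mbox{ in }\OK,\qquad F^a=M_V+\chi(4\eps y)\,b_i(t,x',y,v)\ \mbox{ in }\OF\cap\{|x_1-i|\leq1/2\}.
\]
Then $F^a$ has no jump, and $Z^a=F^a-M_V$ has no flux.

\begin{prop}\label{prcompare}
Let $(f,V,B_0,B_1)$ be a solution on $[0,T]$ of size $\lambda(t)\leq\delta_1$. Assume that $\lambda(t)$ also dominates the bound (\ref{global}) for $F_\eps$. If $\delta_1$ is small, then for every interval $I\subset[t_\eps,T]$ of length at most $1$,
\[
\sup_I\int_\T|F_\eps-F^a|_*^2+\int_I\!\int_\T\omega\,|F_\eps-F^a|_*^2\leq C\eps\exp\Big(C\int_0^T\lambda\,dt\Big).
\]
\end{prop}
\noindent{\bf Proof.} {\it (i) The residual.} Apply (\ref{l1}) to $B_i$, and (\ref{l2}) to its translates in $(t,x')$. We get $\int_0^\infty e^{\sigma y}(|b_i|_\mu^2+|\nabla_{t,x'}b_i|_\mu^2)\,dy\leq C\lambda^2$. By the last inequality in (\ref{norms}), for any $\delta$-weights $G$, which may depend on $y$,
\begin{equation}\label{bG}
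\int_0^\infty(1+y)^2\big(|b_i|_{G,+}^2+|\nabla_{t,x'}b_i|_{G,+}^2\big)\,dy\leq C\lambda^2 .
\end{equation}
The residual $(\dt+v\cdot\nabla_x)F^a-\alpha Q(F^a,F^a)$ vanishes in $\OK$. In $\OF$ it equals $\Er_1+\Er_2$, where $\Er_1=(\dt+v\cdot\nabla_x)M_V$ and, with $\chi=\chi(4\eps y)$,
\[
\Er_2=\eps^{-1}\chi\,Q\big(2(M^i-M_V)+(1-\chi)b_i,\,b_i\big)+v_1(\partial_1\chi)\,b_i+\chi\,\mathcal Db_i .
\]
We have $\|\Er_1\|\leq C\lambda$, and $\int\psi\,\Er_1\,dv=0$ by the Euler equations. The first argument of $Q$ in $\Er_2$ has norm at most $C\lambda\eps y$. So Lemma \ref{leweight} and (\ref{bG}) give $\int_{\OF}|\Er_2|_{G,-}^2\,dx\leq C\eps\lambda^2$.

\step{(ii) Stability.} The difference $R=F_\eps-F^a$ has the form (\ref{dec}) with
\[
p=V_\eps-V,\qquad\M=\int_0^1M_{V+\theta p}\,d\theta,\qquad Z=Z_\eps-Z^a .
\]
This $\M$ satisfies (\ref{adm}) with constant $C\lambda(t_0)$. The equation of Proposition \ref{prenergy} holds with $\tilde S=-\Er_2$ and
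\[
S=Q\big(2(M_V-\mu)+Z_\eps+Z^a,\,Z\big)+2Q(M_{V_\eps}-M_V,Z_\eps)-\eps\,\Er_1,
\]
where $\Er_1,\Er_2$ are extended by zero to $\OK$. By (\ref{Feps}), $|S|_-\leq C\lambda(|Z|_++\varpi|p|+\eps)$. Hence $\Sigma\leq C\lambda(t_0)(D+Y+\eps)$, and (\ref{energy}) becomes
\[
\sup_IE+Y\leq C(E(t_0)+\eps),\qquad E(t_1)+\eps\leq(1+C\lambda(t_0))(E(t_0)+\eps).
\]
Proposition \ref{prinitial}, the Lipschitz continuity of $f$ and $V$ in time, and (\ref{bG}) give $E(t_\eps)\leq C(t_\eps^2+\eps)\leq C\eps$. We conclude by iterating over unit intervals. \qed

\noindent{\bf Proof of Theorem \ref{thlimit}.} {\it (i) Existence.} Consider the functions
\[
F_\eps(t_\eps+t,x,v)\ \mbox{ for }x\in\overline{\OK},\qquad F_\eps(t_\eps+t,i+n_i\eps y,x',v)\ \mbox{ for }0\leq y\leq\frac1{2\eps}.
\]
Let $\phi(v)$ be bounded, with compact support in $\{v_1\neq0\}$. By (\ref{Feps}) and the equation, the integrals of these functions against $\phi$ are uniformly Lipschitz, in $(t,x)$ and in $(t,x',y)$ respectively. Such functions $\phi$ are dense in $L^1(\mu^{3/4}dv)$. By Ascoli's theorem there is a sequence $\eps\to0$ along which these functions converge weakly in $v$, at every point including the interfaces, to nonnegative limits $f$ and $B_i$. In particular $f|_{x_1=i}=B_i|_{y=0}$.

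At each point the products $F_\eps(v)F_\eps(v_*)$ converge weakly as well, under a fixed Gaussian bound. So we can pass to the limit in $Q$, and the differential equations in (\ref{kin}) and (\ref{layer}) hold.

We may also assume that $V_\eps(t_\eps+\cdot)$ converges locally uniformly to some $V$. In $\OF$ we have $Z_\eps\to0$, so the conservation laws give the Euler system. The identity $\int v_1\psi F_\eps\,dv=\Phi(V_\eps)$ at $x_1=i+n_i\eps y$ gives the flux condition in (\ref{layer}). The initial conditions follow from Proposition \ref{prinitial}, and the size from (\ref{Feps}).

\step{(ii) Uniqueness.} Take $\delta_*$ with $C\delta_*\leq\delta_1$. For any solution of size $\delta_1$ on $[0,T]$, Proposition \ref{prcompare} and (\ref{bG}) show that $F_\eps(t)$ converges to $f(t)$ in $\OK$ and to $M_{V(t)}$ in $\OF$, for $0<t\leq T$. This determines $f$ and $V$. The layers are then determined by (\ref{l2}). \qed

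\section{Asymptotic limit}

\noindent{\bf Proof of Theorem \ref{thmain}.} Global existence and (\ref{decay}) were obtained with (\ref{Feps}). Uniqueness and positivity come from the local theory.

\step{(i) Convergence.} We apply Proposition \ref{prcompare} to the solution of Theorem \ref{thlimit}, with $\lambda(t)=C\delta_0(1+t)^{-3/2}$. This function is integrable, so the bound is $C\eps$ for every $T$. By (\ref{bG}), $\int_{\OF}|F^a-M_V|_*^2\,dx\leq C\eps$. This proves (\ref{rate}) for $t\geq t_\eps$. For $t\leq t_\eps$ it follows from Proposition \ref{prinitial} and $t_\eps^2\leq C\eps$.

In $\OF$ we have $\omega\,dx_1\geq e^{-\sigma y}dy$. For $y\leq1/(4\eps)$ we have $\|F^a-B_i\|=\|M_V-M^i\|\leq C\eps y$. So the weighted bound of Proposition \ref{prcompare} gives (\ref{ratelayer}).

\step{(ii) Optimality.} Take $F^0=\mu\,(1+a\,\theta(x_1)g(v))$, with $a>0$ small and $0\neq\theta\in C_c^\infty(-\ell,0)$. We choose $g$ bounded and compactly supported, with $\int\psi g\mu\,dv=0$ and $g={\bf1}_{\{v_2>0\}}$ on the ball $O$. Then (\ref{data}) holds with $\delta_0=O(a)$. By uniqueness, $f$ does not depend on $x'$. For $v\in O$ and $tv_1<\ell$, Duhamel's formula at $x_1=0$ gives
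\[
f-\mu=a\,e^{-\nu t}\theta(-tv_1)\mu g+\int_0^te^{-\nu(t-t')}\,\K(f-\mu)\big(t',(t'-t)v_1,v\big)\,dt'+O(a^2).
\]
By (\ref{kernel}) the integral is continuous in $v_2$. For an open set of $(t,v_1,v_3)$, the first term has a jump of order $a$ across $v_2=0$. So for small $a$ and an interval of positive times, $B_0|_{y=0}=f|_{x_1=0}$ is not a Maxwellian, and $b_0\neq0$.

Let $I$ be a compact interval of such times. By (\ref{ratelayer}), for every $L>0$,
\[
\liminf_{\eps\to0}\ \frac1\eps\int_I\!\int_{\OF}|F_\eps-M_V|_*^2\,dx\,dt\geq\int_I\!\int_0^L|b_0|_*^2\,dy\,dt .
\]
The right side is positive for $L$ large, so the rate cannot be improved. \qed

\end{document}
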